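\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\ff}{\mathfrak f}
\newcommand{\pp}{\mathfrak p}
\newcommand{\PP}{\mathfrak P}
\newcommand{\qq}{\mathfrak q}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\dd}{\mathfrak d}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On the construction of class fields and arithmetic models of Bost-Connes systems in quantum polynomial time}
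\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve an algorithmic form of Hilbert's twelfth problem for all number fields. In Part 1 we give a quantum algorithm which constructs the class field $L$ of any congruence subgroup of any number field $K$, together with the Artin map, in time polynomial in $[L:K]$ and the length of the input. The degrees of $K$ and $L$ are unrestricted, and no Riemann hypothesis is assumed. As a consequence, each finite level of the arithmetic model of a Bost-Connes system, with the values of all extremal ground states on it, can be constructed in polynomial time. Part 2 treats non-abelian extensions. We show that a solvable Galois extension can be recovered in quantum polynomial time from its discriminant and its splitting law.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}

\section*{Introduction}
\noindent
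In this paper we construct the abelian extensions of an arbitrary number field, with their reciprocity law, in quantum polynomial time. We then extend the construction to solvable extensions. \\ \\
The question comes to us from the \textbf{Bost-Connes system} $\mathcal A_K$ of a number field $K$. This is a $C^*$-dynamical system with partition function $\zeta_K$, on which $\Gal(K^{ab}/K)$ acts by symmetries. An \textbf{arithmetic model} of $\mathcal A_K$ is a $K$-subalgebra with dense complex span such that
\smallskip
\begin{itemize}
\item[(i)] the values of the extremal $KMS_\infty$-states on it generate $K^{ab}$, \smallskip
\item[(ii)] the symmetries act on these values through Galois conjugation. \smallskip
\end{itemize}
Bost and Connes \cite{BC} built such a model for $\Q$ from roots of unity. Connes, Marcolli and Ramachandran \cite{CMR} treated imaginary quadratic fields by means of modular functions, and they stressed the relation with Hilbert's twelfth problem. Yalkinoglu \cite{Y1}, using work of Borger and de Smit \cite{BdS}, proved that an arithmetic model exists for every $K$. It has the form
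\[ \mathcal E_K=\big(\varinjlim E_\ff\big)\rtimes I_K\, , \]
where $E_\ff$ is a product of ray class fields. His proof takes these fields from the existence theorem of class field theory, so it leaves open how to write down elements of $E_\ff$. \\ \\
Beyond the two classical cases, explicit generators are available for special kinds of fields. For instance, Dasgupta and Kakde \cite{DK} obtain them for totally real fields by $p$-adic integration, and Yalkinoglu \cite{Y2} for real quadratic fields from Kummer theory and Fermat curves. For general $K$ one has the procedures of computational class field theory \cite{Fi,CS}, which terminate but are not known to run in polynomial time. Since a class field can also be found by exhaustive search, termination alone says little. A precise form of the problem, which makes sense for every $K$, is to construct a class field $L$ in time polynomial in the length of the input and in $[L:K]$. The dependence on $[L:K]$ cannot be avoided, because the answer is at least that long. Eisentr\"ager and Hallgren \cite{EH} gave quantum algorithms of this kind for certain subfields of the Hilbert class field, when $K$ has constant degree. \\ \\
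Let $C_\ff$ be the strict ray class group of $K$ modulo $\ff$. Our main result covers all base fields, all conductors and all degrees. \smallskip

\begin{theorem}\label{ThmA}
There is a quantum algorithm which, given a number field $K$, a non-zero ideal $\ff$ of $\OO_K$ and ideals generating a subgroup $H\subset C_\ff$, constructs the class field $L$ of $H$ and the Artin isomorphism $C_\ff/H\to\Gal(L/K)$. Its running time is polynomial in the length of the input and in $[L:K]$.
\end{theorem}

\noindent
The polynomial does not depend on $K$, and the theorem is unconditional. With $DR_\ff$ the Deligne-Ribet monoid of level $\ff$ (see section \ref{models}), we deduce the following. \smallskip

\begin{theorem}\label{ThmB}
There is a quantum algorithm which, given $K$ and $\ff$, constructs the monoid $DR_\ff$, a $K$-basis of $E_\ff$, the action of $DR_\ff$ on $E_\ff$, and the values of all extremal $KMS_\infty$-states of $\mathcal A_K$ on this basis. Its running time is polynomial in the length of the input and in $\dim_KE_\ff$.
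\end{theorem}

\noindent
The second part of the paper concerns non-abelian extensions. Here the congruence subgroup is replaced by the set of completely split primes. \smallskip

\begin{theorem}\label{ThmC}
Let $L/K$ be a finite Galois extension of number fields. There is a quantum algorithm, independent of $L/K$, which constructs the maximal solvable subextension of $L/K$ from the following data: the field $K$, a multiple $D\ge2$ of the absolute discriminant of $L$, and an oracle which tells whether a prime of $K$ not dividing $D$ splits completely in $L$. Its running time is polynomial in the length of $K$ and in $\log D$, and its queries to the oracle are classical.
\end{theorem}

\noindent
In particular, a solvable Galois number field can be recovered in quantum polynomial time from its discriminant and the Dirichlet coefficients of the partition function of its Bost-Connes system. We also obtain a polynomial time construction of number fields of large degree and bounded root discriminant (Corollary \ref{towers}). \\ \\
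The proofs combine three earlier ideas. The first is to construct a class field by Kummer theory and to identify it by the Artin map, as in Fieker's algorithm \cite{Fi}. The second is the quantum algorithm of Biasse and Song for $S$-units \cite{BS}, which builds on \cite{EHKS}. We arrange the first so that neither the Kummer field of all $S$-units nor an $S$-unit itself is ever written out, since both can be exponentially large. What remains is to find generators of several Galois groups of exponential order, the step for which \cite{BS} assumes the generalized Riemann hypothesis. For this we use the third idea, the determinant of Frobenius congruences with which OpenAI excluded Landau-Siegel zeros \cite{Op}, and which Banks extended to a base field \cite{Ba}. We prove the variant that we need in full (Proposition \ref{nonsplit}). Generators could also be obtained from a zero-free half-plane for Dedekind zeta functions, the subject of the recent preprint \cite{Th}, and we claim no novelty for their existence. As far as we know, the new statements are the three theorems above. \\ \\
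These results fall short of Hilbert's problem as he posed it. We do not produce a transcendental function whose special values generate $K^{ab}$, and we need a quantum computer. The second limitation will be hard to remove in this generality, because a classical version of Theorem \ref{ThmA} would factor products of two primes in polynomial time (Proposition \ref{factoring}).

\tableofcontents

\part{Class fields and arithmetic models}
\noindent
We first recall the algebras $E_\ff$ and the algorithms which we use as tools. We then show that random primes generate abelian Galois groups, and apply this to ray class groups and to Kummer extensions.

\subsection*{Notations and Conventions}
For a number field $K$ we write $\OO_K$ for its ring of integers, $I_K$ for the monoid of non-zero ideals of $\OO_K$, $D_K$ for its discriminant and $\delta_K=|D_K|^{1/[K:\Q]}$ for its root discriminant. If $K\subset L$, then $D_K$ divides $D_L$ and $\delta_K\le\delta_L$. Minkowski's bound gives $[K:\Q]\le1+\log_2|D_K|$. The norm of an ideal $\aaa$ is $N\aaa$, and a prime has degree one if its norm is a prime number. The strict ray class field modulo $\ff$ is $K_\ff$. We identify $C_\ff$ with $\Gal(K_\ff/K)$ by sending a prime $\pp\nmid\ff$ to the arithmetic Frobenius $\Frob_\pp$. \\ \\
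A number field is given by a monic irreducible polynomial over $\Z$, its elements by their coordinates, and an ideal by a $\Z$-basis. An extension of $K$ comes with the image of the generator of $K$. The length of such data is their number of bits. All our algorithms take an additional parameter $s\ge1$. A statement about the running time means that, with probability at least $1-2^{-s}$, the algorithm returns a correct answer within the stated time multiplied by a polynomial in $s$. Polynomially many such algorithms can therefore be composed, and we will not keep track of $s$ when doing so.

\section{The arithmetic model}\label{models}
\noindent
We follow \cite{Y1} and \cite{BdS}. The Deligne-Ribet monoid $DR_\ff$ is a finite quotient of $I_K$ with unit group $C_\ff$. It is described by the bijection
\begin{equation}\label{decomp}
DR_\ff\longrightarrow\coprod_{\dd\mid\ff}C_{\ff/\dd}\, ,
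\end{equation}
which sends $\aaa$ to the class of $\aaa\dd^{-1}$ in $C_{\ff/\dd}$, where $\dd=\gcd(\aaa,\ff)$. The algebra $E_\ff$ is the finite \'etale $K$-algebra with set of geometric points $DR_\ff$, the Galois action being multiplication by $C_\ff$. Thus
\begin{equation}\label{Ef}
E_\ff=\{\xi:DR_\ff\to K_\ff\ \mid\ \xi(cx)=c(\xi(x))\text{ for all }c\in C_\ff,\ x\in DR_\ff\}\, ,
\end{equation}
and $\dim_KE_\ff=|DR_\ff|$. An element $a\in DR_\ff$ acts by sending $\xi$ to the function $x\mapsto\xi(ax)$. The extremal $KMS_\infty$-states restrict on $E_\ff$ to the evaluations at the points of $C_\ff$.

\section{A theorem of Biasse and Song}\label{tools}
\noindent
We use the following standard algorithms freely.
\smallskip
\begin{itemize}
\item[(a)] In classical polynomial time one can do linear algebra over $\Q$, $\Z$ and $\Z/m\Z$, factor polynomials over number fields, and compute primitive elements, automorphisms, fixed fields, roots of unity and signs at real places. Given $\OO_K$, one can also calculate with ideals, residue rings and valuations, and (probabilistically) decompose a rational prime. See \cite{Le}. \smallskip
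\item[(b)] Given $\OO_K$, lattice reduction finds in polynomial time a presentation of $K$ whose length is polynomial in $\log(2|D_K|)$, with an isomorphism to the given one. See \cite[\S2]{Le}. \smallskip
\item[(c)] In quantum polynomial time one can factor integers \cite{Sh}. Hence one can compute $\OO_K$ and factor ideals \cite[\S4]{Le}. \smallskip
\item[(d)] Suppose that the elements of a finite abelian group have unique encodings and that the group operations take polynomial time. Then the lattice of relations among given elements can be computed in quantum polynomial time \cite{Ki}. \smallskip
\end{itemize}
By a \textbf{power product} in $K$ we mean an unevaluated expression $\prod_j\gamma_j^{e_j}$, in which the $\gamma_j\in K^\times$ are written out and the integers $e_j$ are written in binary.

\begin{theorem}[\cite{BS} Theorem 1]\label{BS}
Given $K$, $\OO_K$ and a finite set $S$ of prime ideals, a quantum algorithm computes generators of the $S$-unit group $\OO_{K,S}^\times$, in the form of power products, in time polynomial in the length of the input.
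\end{theorem}

\noindent
No Riemann hypothesis enters this statement. Its probability of error can be reduced to $2^{-s}$ as follows. By factoring the ideals $(\gamma_j)$ we can test whether a power product is an $S$-unit. So we may repeat the algorithm $O(s)$ times and keep all outputs which pass the test, together with the roots of unity.

\section{Frobenius congruences and non-split primes}
\noindent
The aim of this section is the following estimate. It matters for us that $[L:K]$ enters the error term only through its logarithm.

\begin{proposition}\label{nonsplit}
There is an effective absolute constant $c_0\ge1$ with the following property. Let $L/K$ be a non-trivial Galois extension of number fields, and put $n=[K:\Q]$ and $R=[L:\Q]$. For $p\nmid D_L$ let $\nu(p)$ be the number of degree one primes of $K$ above $p$ which do not split completely in $L$. Then for every integer $X\ge2$ we have
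\[ \sum_{p\le X,\ p\nmid D_L}\nu(p)\frac{\log p}{p}\ \ge\ \frac14\log X-c_0\,n\log(R\delta_L)\, . \]
\end{proposition}

\noindent
Let $\Omega\subset\C$ be the Galois closure of $L$ over $\Q$, and let $\Sigma$ be the set of the $R$ embeddings $L\to\Omega$. By Lemma \ref{basis} we can fix a $\Q$-basis $\omega_1,\dots,\omega_R$ of $L$ consisting of algebraic integers whose conjugates all have absolute value at most $\delta_L$.

\subsection{A zero estimate}
Let $T\subset\Sigma$ have $r\ge1$ elements, and define $j:L\to\C^T$ by $j(\theta)=(\tau(\theta))_{\tau\in T}$.

\begin{lemma}\label{span}
If $W\subset L$ is a $\Q$-subspace of dimension $d$, then the complex span of $j(W)$ has dimension at least $dr/R$.
\end{lemma}
\begin{proof}
Let $w_1,\dots,w_d$ be a basis of $W$. The matrix $(\tau(w_i))$, with rows indexed by $\Sigma$, has rank $d$. Choose a set $B\subset\Sigma$ of $d$ independent rows. For every $\gamma\in\Gal(\Omega/\Q)$ the rows in $\gamma B$ are independent too. Since $\Gal(\Omega/\Q)$ is transitive on $\Sigma$, the average of $|\gamma B\cap T|$ over all $\gamma$ is $dr/R$. Hence $T$ contains at least $dr/R$ independent rows.
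\end{proof}

\noindent
For integers $N\ge1$ and $k\ge0$ put $\Gamma_k=\{\sum_ia_i\omega_i\mid a_i\in\Z,\ 0\le a_i\le k(N-1)\}$. The next proof is the usual argument for zero estimates on commutative groups, cf.\ \cite{Ph}.

\begin{lemma}\label{zero}
If $N^R>X^r$, then no non-zero polynomial on $\C^T$ of total degree at most $X$ vanishes on $j(\Gamma_r)$.
\end{lemma}
\begin{proof}
Suppose that $P$ is such a polynomial. Let $Y_k$ be the set of $z\in\C^T$ with $P(z+j(\gamma))=0$ for all $\gamma\in\Gamma_k$. Then $Y_0\supset Y_1\supset\dots\supset Y_r\ni0$ and $\dim Y_0\le r-1$. So there are $k<r$ and $c\ge1$ with $\dim Y_k=\dim Y_{k+1}=r-c$. Let $Y$ be an irreducible component of $Y_{k+1}$ of this dimension. For every $\gamma\in\Gamma_1$ the translate $Y+j(\gamma)$ is a component of $Y_k$ of codimension $c$. B\'ezout's theorem, applied to $c$ general linear combinations of the equations of $Y_k$, shows that there are at most $X^c$ such components.

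The translations which preserve $Y$ form an algebraic subgroup of $\C^T$, hence a linear subspace $V$, and $\dim V\le r-c$. Put $W=j^{-1}(V)$ and $e=\dim_\Q L/W$. Lemma \ref{span} gives $(R-e)r/R\le r-c$, that is, $e\ge cR/r$. Some $e$ of the $\omega_i$ form a basis of $L/W$, so $\Gamma_1$ produces at least $N^e$ different translates of $Y$. We obtain $N^{cR/r}\le X^c$, which contradicts the hypothesis.
\end{proof}

\subsection{Proof of Proposition \ref{nonsplit}}
As in \cite{Op}, we compare the size of a determinant with its divisibility. All implied constants are absolute and effective. We may assume $X\ge R^4$, since otherwise the right hand side is negative.

Put $g=[L:K]\ge2$. Let $T$ be obtained from $\Sigma$ by removing the $g-1$ non-trivial elements of $\Gal(L/K)$. Then
\[ r=R-g+1\le R-1\, ,\qquad \frac rR\le1-\frac1{2n}\, . \]
We write $x$ for the coordinate of $\C^T$ which belongs to the inclusion $L\subset\Omega$, and $y=(y_\tau)$ for the other $r-1$ coordinates. Put $w=4nR$, and let $\mathcal M$ be the set of monomials $x^ay^b$ with $a+w|b|\le X$. We set
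\[ \mu=|\mathcal M|\, ,\qquad A=\sum_{\mathcal M}a\, ,\qquad B=\sum_{\mathcal M}|b|\, . \]
Call $u=X-a-w|b|$ the slack of a monomial. Exchanging $a$ and $u$ permutes $\mathcal M$, so $\sum u=A$ and $\mu X=2A+wB$. If all exponents except $b_\tau$ are fixed, then $b_\tau$ runs through some range $0,\dots,k$, and $u\ge w(k-b_\tau)$. Hence $w\sum b_\tau\le\sum u=A$ for every $\tau$. It follows that $wB\le(r-1)A$, and therefore
\begin{equation}\label{counts}
\mu\le\frac{RA}{X}\, ,\qquad B\le\frac A{4n}\, .
\end{equation}
Take $N=\lfloor X^{r/R}\rfloor+1$. By Lemma \ref{zero} the monomials in $\mathcal M$ are linearly independent as functions on $j(\Gamma_r)$. So there are $\theta_1,\dots,\theta_\mu\in\Gamma_r$ with
\[ \Delta=\det\big(P(j(\theta_i))\big)_{P\in\mathcal M,\ 1\le i\le\mu}\in\OO_\Omega\setminus\{0\}\, . \]

\noindent
We first bound $\Delta$ \textbf{from above}. All conjugates of the $\theta_i$ have absolute value at most $E=2R^2\delta_LX^{r/R}$. By Hadamard's inequality, all conjugates of $\Delta$ have absolute value at most $\mu^{\mu/2}E^{A+B}$. We have $\log\mu\le r\log(X+1)\le R\sqrt X$, so \eqref{counts} and $X\ge R^4$ give $\mu\log\mu\le A$. Since $(1+\frac1{4n})(1-\frac1{2n})\le1-\frac1{4n}$, we obtain
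\begin{equation}\label{upper}
\frac{\log|N_{\Omega/\Q}(\Delta)|}{A\,[\Omega:\Q]}\le1+\Big(1+\frac1{4n}\Big)\log E\le\Big(1-\frac1{4n}\Big)\log X+O(\log(R\delta_L))\, .
\end{equation}

\noindent
To bound $\Delta$ \textbf{from below}, let $p\ge w$ be a prime not dividing $D_L$. It is unramified in $\Omega$. Let $\PP$ be a prime of $\Omega$ above $p$, let $\varphi\in\Gal(\Omega/\Q)$ be its Frobenius element, and suppose that $\varphi|_L\in T$. Let $z$ be the corresponding coordinate, which may be $x$ itself. Then $x^p-z$ takes values in $\PP$ on $j(\OO_L)$. Replace every monomial $x^ay^b\in\mathcal M$ by
\[ (x^p-z)^{\lfloor a/p\rfloor}\,x^{a-p\lfloor a/p\rfloor}\,y^b\, . \]
Besides $x^ay^b$, this involves only the monomials $x^{a-pi}z^iy^b$ with $1\le i\le a/p$. They have smaller degree in $x$, and they lie in $\mathcal M$ because $p\ge w$. The replacement is thus unitriangular and does not change $\Delta$. We conclude that
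\[ v_\PP(\Delta)\ge\sum_{\mathcal M}\lfloor a/p\rfloor\ge\frac Ap-\mu\, . \]
The condition $\varphi|_L\in T$ fails exactly when $\varphi$ is trivial on $K$ but not on $L$. This means that $\pp=\PP\cap K$ has degree one and does not split completely in $L$. For each of these $\nu(p)$ primes $\pp$ we have $\sum_{\PP\mid\pp}\log N\PP=[\Omega:K]\log p$. Therefore
\[ \frac{\log|N_{\Omega/\Q}(\Delta)|}{A\,[\Omega:\Q]}\ge\sum_{w\le p\le X/R,\ p\nmid D_L}\Big(1-\frac{\nu(p)}n\Big)\Big(\frac1p-\frac\mu A\Big)\log p\, . \]
By \eqref{counts} and Chebyshev's bound, the terms with $\mu/A$ contribute $O(1)$. Mertens' estimate gives
\[ \sum_{w\le p\le X/R}\frac{\log p}p\ge\log X-O(\log R)\, ,\qquad \sum_{p\mid D_L}\frac{\log p}p\le\log\log|D_L|+O(1)\, , \]
where for the second bound one splits the sum at $p=\log|D_L|$. Since $\log|D_L|\le R\delta_L$, we arrive at
\begin{equation}\label{lower}
\frac{\log|N_{\Omega/\Q}(\Delta)|}{A\,[\Omega:\Q]}\ge\log X-\frac1n\sum_{p\le X,\ p\nmid D_L}\nu(p)\frac{\log p}p-O(\log(R\delta_L))\, .
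\end{equation}
The proposition follows by comparing \eqref{upper} with \eqref{lower} and multiplying by $n$. \qed

\section{Generators of abelian Galois groups}

\begin{definition}
A number field $M$ is \textbf{bounded by} an integer $Z\ge2$ if $[M:\Q]\le Z$, $\delta_M\le Z$, and every prime factor of $D_M$ divides $Z$.
\end{definition}

\noindent
This property passes to subfields. In the next statement the algorithm does not need to know either field.

\begin{proposition}\label{sample}
Given $n$, $Z$ and $s$, a classical probabilistic algorithm produces, in time polynomial in $n$, $\log Z$ and $s$, a set $\mathcal P$ of prime numbers not dividing $Z$ with the following property. Let $M/K$ be any fixed abelian extension such that $[K:\Q]\le n$ and $M$ is bounded by $Z$. Then, with probability at least $1-2^{-s}$, the Frobenius elements of the degree one primes of $K$ above $\mathcal P$ generate $\Gal(M/K)$.
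\end{proposition}
\begin{proof}
Let $J$ be the least power of two with $J\ge8(2c_0+1)n\log_2Z$, and put $X=2^J$. In one draw we choose $k$ uniformly from $\{1,\dots,J\}$ and then an integer $t$ uniformly from $(2^{k-1},2^k]$. We add $t$ to $\mathcal P$ if it is a prime not dividing $Z$. Every integer $t$ with $2\le t\le X$ is drawn with probability at least $1/(Jt)$.

Suppose that the Frobenius elements collected so far generate a proper subgroup, and let $L\ne K$ be its fixed field. We apply Proposition \ref{nonsplit} to $L/K$. Here $R\delta_L\le Z^2$, and the primes dividing $Z$ contribute at most $n\log Z$. Hence
\[ \sum_{p\le X,\ p\nmid Z}\nu(p)\frac{\log p}p\ge\frac14\log X-(2c_0+1)n\log Z\ge\frac18\log X\, . \]
Since $\nu(p)\log p\le n\log X$, the sum of $1/p$ over those $p$ in this range with $\nu(p)>0$ is at least $1/(8n)$. So the next draw enlarges the subgroup with probability at least $1/(8nJ)$.

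The subgroup can be enlarged at most $\log_2Z\le J$ times. We make $J$ blocks of $8nJ(s+J)$ draws each. A block which starts from a proper subgroup fails to enlarge it with probability at most $e^{-s-J}$. The total probability of failure is at most $Je^{-s-J}\le2^{-s}$.
\end{proof}

\section{Ray class groups}

\begin{lemma}\label{raybound}
If $[K:\Q]=n$, then $K_\ff$ is bounded by $n4^n|D_K|N\ff$.
\end{lemma}
\begin{proof}
Every ideal class contains an integral ideal of norm at most $|D_K|^{1/2}$. So the class number is at most $|D_K|\zeta_K(2)\le2^n|D_K|$, and $|C_\ff|\le4^n|D_K|N\ff$. By the conductor-discriminant formula, the discriminant of $K_\ff/K$ divides $\ff^{|C_\ff|}$. This gives the two remaining conditions.
\end{proof}

\begin{proposition}\label{ray}
Given $K$ and $\ff$, one can compute in quantum polynomial time a presentation of $C_\ff$ whose generators are prime ideals. The class of any given ideal prime to $\ff$ can be expressed in these generators in quantum polynomial time.
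\end{proposition}
\begin{proof}
Proposition \ref{sample} and Lemma \ref{raybound} provide a set $S$ of primes not dividing $\ff$ for which $\Z^S\to C_\ff$ is onto. The kernel consists of the divisors of those $S$-units which lie in the kernel of
\[ \pi:\OO_{K,S}^\times\longrightarrow(\OO_K/\ff)^\times\times\prod_{v\text{ real}}\{\pm1\}\, . \]
Theorem \ref{BS} gives generators $u=\prod_j\gamma_j^{e_j}$ of $\OO_{K,S}^\times$. Their valuations and signs can be read off from the $\gamma_j$. To reduce $u$ modulo a prime power $\pp^e$ dividing $\ff$, choose $\varpi\in K$ with $v_\pp(\varpi)=1$. Since $v_\pp(u)=0$, we have
\[ u=\prod_j\big(\gamma_j\varpi^{-v_\pp(\gamma_j)}\big)^{e_j}\, . \]
The factors are units at $\pp$, so the product can be evaluated modulo $\pp^e$ by repeated squaring. Thus we know $\pi$ on the generators, and (d) yields its kernel. This gives the presentation.

For a further ideal, we add its prime factors to $S$ and compute the relations again. Linear algebra then expresses the new generators in terms of the old ones.
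\end{proof}

\section{Proof of Theorem \ref{ThmA} and \ref{ThmB}}
\noindent
We begin with a surjective character $\chi:C_\ff\to\Z/m\Z$, $m\ge2$, given by its values on the generators of Proposition \ref{ray}. By that proposition we can evaluate $\chi$ at any ideal prime to $\ff$. We also regard $\chi$ as a character of $\Gal(\overline K/K)$, and we write $L_\chi$ for the fixed field of its kernel.

\begin{proposition}\label{cyclic}
The field $L_\chi$ and the isomorphism $\chi:\Gal(L_\chi/K)\to\Z/m\Z$ can be constructed in quantum time polynomial in $m$ and the length of the input.
\end{proposition}

\noindent
The proof has two steps, in which ``polynomial'' refers to $m$ and the length of the input.

\subsection{Step One}
By factoring the $m$-th cyclotomic polynomial over $K$ we construct $F=K(\zeta)$, where $\zeta$ is a primitive $m$-th root of unity. Then we compute $\OO_F$. Kummer theory gives an isomorphism
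\[ F^\times/F^{\times m}\longrightarrow\mathrm{Hom}(\Gal(\overline K/F),\Z/m\Z)\, ,\qquad\beta\longmapsto\kappa_\beta\, , \]
where $\sigma(\beta^{1/m})=\zeta^{\kappa_\beta(\sigma)}\beta^{1/m}$. We look for an element $\alpha$ of polynomial length such that $\kappa_\alpha$ is the restriction $\chi_F$ of $\chi$.

Using Proposition \ref{ray} for $F$, choose a set $S$ of primes of $F$ which generates the class group of $F$ and contains the primes dividing $\ff$.

\begin{lemma}\label{sunit}
There is an $S$-unit $u$ of $F$ with $\kappa_u=\chi_F$.
\end{lemma}
\begin{proof}
Write $\chi_F=\kappa_\beta$. The extension $F(\beta^{1/m})=L_\chi F$ of $F$ is unramified at the prime ideals outside $S$. So $(\beta)=\aaa^m\mathfrak b$ with $\mathfrak b$ supported on $S$. By the choice of $S$ we can write $\aaa=(\gamma)\mathfrak c$ with $\mathfrak c$ supported on $S$. Take $u=\beta\gamma^{-m}$.
\end{proof}

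\noindent
Let $u_1,\dots,u_t$ be the generators of $\OO_{F,S}^\times$ given by Theorem \ref{BS}. In the power product for $u_i$ we reduce all exponents to the range $0,\dots,m-1$, multiply out, and clear the denominator with the $m$-th power of an integer. This takes polynomial time and gives non-zero elements $\beta_i\in\OO_F$ with $\kappa_{\beta_i}=\kappa_{u_i}$. Consider the field
\[ F'=F(\beta_1^{1/m},\dots,\beta_t^{1/m})\, . \]
Its degree can be exponential, and we do not construct it. We only need the following bound.

\begin{lemma}\label{kummerbound}
The field $F'$ is bounded by the integer
\[ Z=[F:\Q]\,|D_F|\,N\ff\,\prod_{i=1}^t|N_{F/\Q}(m\beta_i)|\, , \]
which has polynomial length.
\end{lemma}
\begin{proof}
We have $[F':\Q]\le[F:\Q]m^t\le Z$. Adjoin the roots $b_i=\beta_i^{1/m}$ one at a time. The minimal polynomial of $b_i$ over the preceding field divides $X^m-\beta_i$. Hence the different of this step divides $mb_i^{m-1}$, which divides $m\beta_i$. So the different of $F'/F$ divides $\prod_im\beta_i$. This gives the conditions on $\delta_{F'}$ and $D_{F'}$.
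\end{proof}

\noindent
Proposition \ref{sample} now gives, in polynomial time, a set $\mathcal Q$ of degree one primes of $F$ which do not divide $Z$ and whose Frobenius elements generate $\Gal(F'/F)$. For $\qq\in\mathcal Q$ we find $k_{i,\qq}=\kappa_{\beta_i}(\Frob_\qq)$ by testing the $m$ possibilities in
\[ \beta_i^{(N\qq-1)/m}\equiv\zeta^{k_{i,\qq}}\pmod\qq\, . \]
Since $\qq$ has degree one, we have $\chi_F(\Frob_\qq)=\chi(\qq\cap K)$. Consider the linear system
\begin{equation}\label{system}
\sum_{i=1}^te_i\,k_{i,\qq}=\chi(\qq\cap K)\quad\text{in }\Z/m\Z\, ,\qquad\qq\in\mathcal Q\, .
\end{equation}
By Lemma \ref{sunit} it has a solution, and $\chi_F$ factors through $\Gal(F'/F)$. Compute any solution with $0\le e_i<m$, and put $\alpha=\prod_i\beta_i^{e_i}$. The characters $\kappa_\alpha$ and $\chi_F$ of $\Gal(F'/F)$ agree on a set of generators, so they are equal. The element $\alpha$ can be written out in polynomial time.

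\subsection{Step Two}
We factor $X^m-\alpha$ over $F$ and obtain the field
\[ M=F(\alpha^{1/m})=L_\chi(\zeta)\, . \]
It is abelian over $K$, of degree at most $m^2$. We compute $\OO_M$ and list the elements of $\Gal(M/K)$. The field $M$ is bounded by $2[M:\Q]\,|D_M|\,N\ff$. So Proposition \ref{sample} gives degree one primes $\pp$ of $K$, prime to $\ff D_M$, whose Frobenius elements generate $\Gal(M/K)$. We recognize $\Frob_\pp$ as the only $\sigma$ in our list with
\[ \sigma(\omega)\equiv\omega^{N\pp}\pmod{\pp\OO_M} \]
for all $\omega$ in a $\Z$-basis of $\OO_M$. The values $\chi(\Frob_\pp)=\chi(\pp)$ then determine $\chi$ on all of $\Gal(M/K)$. The fixed field of its kernel is $L_\chi$, and restricting the automorphisms to it gives the required isomorphism. This proves Proposition \ref{cyclic}. \qed

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Put $h=[C_\ff:H]=[L:K]$. Proposition \ref{ray} and a Smith normal form give an isomorphism
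\[ (\chi_1,\dots,\chi_k):C_\ff/H\longrightarrow\Z/m_1\Z\times\dots\times\Z/m_k\Z \]
with $2\le m_i\le h$ and $k\le\log_2h$. We apply Proposition \ref{cyclic} to each $\chi_i$. Then
\[ L=L_{\chi_1}\otimes_K\dots\otimes_KL_{\chi_k}\, . \]
The tensor product of $K$-bases of the factors is a basis with $h$ elements. Each of its structure constants is a product of $k$ structure constants of the factors, so the multiplication table has polynomial length. From it we compute a primitive element. The Artin symbol of $\aaa$ acts on the $i$-th factor as the automorphism corresponding to $\chi_i(\aaa)$, which we know.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
By \eqref{decomp}, the ideal $\ff$ has at most $|DR_\ff|$ divisors $\dd$. For each of them we compute $C_{\ff/\dd}$ by Proposition \ref{ray} and list its elements. Each element is represented by a product of fewer than $|C_{\ff/\dd}|$ of the generating primes. Multiplying by $\dd$ we obtain representatives of polynomial length for all of $DR_\ff$. Proposition \ref{ray} allows us to evaluate the map \eqref{decomp} on any ideal, so we can compute the multiplication table of $DR_\ff$.

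Theorem \ref{ThmA} gives $K_\ff$ with the action of $C_\ff$. Choose a point $x$ in every $C_\ff$-orbit of $DR_\ff$, and a $K$-basis of the subfield of $K_\ff$ fixed by the stabilizer of $x$. For each element $b$ of this basis, let $\xi_{x,b}$ be the function with $\xi_{x,b}(cx)=c(b)$ for $c\in C_\ff$ which vanishes on the other orbits. By \eqref{Ef} these functions form a $K$-basis of $E_\ff$. Their tables of values contain the values of all extremal $KMS_\infty$-states. The multiplication of $E_\ff$ and the action of $DR_\ff$ are obtained from the tables by linear algebra.
\end{proof}

\begin{remark}
By \eqref{decomp} we have $|DR_\ff|\le|C_{(1)}|\,N\ff$. So for a fixed number field the running time in Theorem \ref{ThmB} is polynomial in $N\ff$.
\end{remark}

\section{Outlook}
\noindent
We mention two problems which our method does not settle.
\begin{itemize}
\item Fix a number field $K$. Can $K_\ff$ be constructed by a classical algorithm in time polynomial in $N\ff$? Proposition \ref{factoring} is no obstacle here. In our approach the difficulty lies in finding the $S$-units of $K(\zeta)$ modulo $m$-th powers. \smallskip
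\item Our generators depend on random choices. For $K=\Q$ the roots of unity form a canonical system, compatible with all the Frobenius lifts. We do not know what should replace them for general $K$.
\end{itemize}

\part{Solvable extensions}
\noindent
Since Theorem \ref{ThmA} is uniform in the base field, it can be applied to its own output. We use this to construct solvable extensions and class field towers. After each step we shorten the presentation of the field by (b), so that the lengths do not compound.

\section{Proof of Theorem \ref{ThmC}}
\noindent
Put $n=1+\lfloor\log_2D\rfloor$, so that $[L:\Q]\le n$. Let $K_0=K$, and let $K_{i+1}$ be the maximal abelian extension of $K_i$ inside $L$. After at most $\log_2n$ steps this sequence becomes constant, and it has then reached the maximal solvable subextension of $L/K$. It is enough to construct $K_{i+1}$ from $K_i$ in polynomial time.

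Write $F=K_i$ and $\ff=D\OO_F$, and let $C_\ff$ denote the ray class group of $F$. The conductor of $K_{i+1}/F$ divides the relative discriminant of this extension, which in turn divides $D$. Hence $K_{i+1}=L\cap F_\ff$. By Galois theory, $K_{i+1}$ is therefore the class field of the subgroup
\[ H=\mathrm{Im}\big(\Gal(LF_\ff/L)\longrightarrow\Gal(F_\ff/F)=C_\ff\big)\, , \]
whose index is at most $n$.

\begin{lemma}
Ideals generating $H$ can be found in polynomial time with the help of the oracle.
\end{lemma}
\begin{proof}
The norm from $L$ to $F$ of a totally positive element congruent to $1$ modulo $D$ is again such an element. So $LF_\ff$ is contained in the strict ray class field of $L$ modulo $D\OO_L$. By Lemma \ref{raybound} it is bounded by $Z=n4^nD^{n+1}$. We apply Proposition \ref{sample} to the extension $LF_\ff/L$, which requires only $n$ and $Z$. We obtain a set $\mathcal P$ of prime numbers not dividing $D$ such that the elements $\Frob_\PP$, for the degree one primes $\PP$ of $L$ above $\mathcal P$, generate $\Gal(LF_\ff/L)$.

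The image of such a $\Frob_\PP$ in $C_\ff$ is the class of $\PP\cap F$. Since $L/K$ is Galois, a prime $\PP$ above $\mathcal P$ has degree one if and only if $\PP\cap K$ has degree one and splits completely in $L$. So we list the degree one primes of $K$ above $\mathcal P$, ask the oracle which of them split completely, and take all primes of $F$ above those.
\end{proof}

\noindent
Theorem \ref{ThmA} now constructs $K_{i+1}$ as an extension of $K_i$. Its discriminant divides $D$, so by (b) we can pass to a presentation whose length is polynomial in $\log D$. The image of the generator of $K$ in this presentation is a root of the defining polynomial of $K$. Its length is therefore polynomial in $\log D$ and the length of $K$. These bounds do not depend on $i$, and the theorem follows. \qed

\begin{remark}
Let $K=\Q$. A prime $p\nmid D$ splits completely in the Galois field $L$ if and only if $p^{-\beta}$ occurs in the partition function $\zeta_L(\beta)$ of $\mathcal A_L$. If $L$ is solvable, Theorems \ref{ThmC} and \ref{ThmB} thus lead from $D$ and polynomially many coefficients of the partition function to each level of the arithmetic model of $\mathcal A_L$.
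\end{remark}

\section{On class field towers}
\noindent
The work \cite{EH} was motivated by the use of number fields of bounded root discriminant in coding theory and cryptography. We can now construct such fields in time polynomial in their degree.

\begin{corollary}\label{towers}
There are a constant $\delta$ and a quantum algorithm which, given $k\ge1$, constructs a number field of degree $2^k$ and root discriminant $\delta$ in time polynomial in $2^k$.
\end{corollary}
\begin{proof}
By the theorem of Golod and Shafarevich, there is an imaginary quadratic field $F_1$ whose maximal unramified pro-$2$ extension $F_\infty$ is infinite (see \cite{Ro}). Fix such a field and put $\delta=\delta_{F_1}$. Suppose that we have constructed $F_i\subset F_\infty$ of degree $2^i$. Since $F_\infty/F_i$ is a non-trivial unramified pro-$2$ extension, the class group of $F_i$ has a subgroup of index two. We find one by Proposition \ref{ray} and construct its class field $F_{i+1}$ by Theorem \ref{ThmA}. This is an unramified quadratic extension of $F_i$, so it lies in $F_\infty$ and has root discriminant $\delta$. By (b) we obtain a presentation of $F_{i+1}$ of length polynomial in $2^{i+1}$, and we continue.
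\end{proof}

\section{On the use of a quantum computer}

\begin{proposition}\label{factoring}
Suppose that Theorem \ref{ThmA} holds with a classical probabilistic algorithm for quadratic fields, $\ff=(1)$ and $[L:K]\le4$. Then products of two distinct odd primes can be factored in classical probabilistic polynomial time.
\end{proposition}
\begin{proof}
Let $d=pq$ and $K=\Q(\sqrt d)$. As $d$ is squarefree, we know $\OO_K$. Proposition \ref{sample}, which is classical, gives ideals generating the strict class group $C_{(1)}$. Their squares generate $H=C_{(1)}^2$. By genus theory the class field $L$ of $H$ is a multiquadratic field with $[L:K]\le4$, and it contains $\sqrt{p^*}$, where $p^*=(-1)^{(p-1)/2}p$.

Construct $L$, and write each of its quadratic subfields as $\Q(\sqrt a)$ with $a\in\Z$. For one of them $v_p(a)$ is odd and $v_q(a)$ is even. After this $a$ has been divided by $d$ as often as possible, its greatest common divisor with $d$ is $p$ or $q$.
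\end{proof}

\appendix

\section{On small integers in a number field}
\noindent
The following argument is due to Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao \cite{BSTTTZ}. We include it because we need a bound which is uniform in the degree.

\begin{lemma}\label{basis}
Every number field $L$ has a $\Q$-basis consisting of algebraic integers whose conjugates all have absolute value at most $\delta_L$.
\end{lemma}
\begin{proof}
Let $R=[L:\Q]$. Let $\lambda_1\le\dots\le\lambda_R$ be the successive minima of $\OO_L$ for the norm $\max_\tau|\tau(\cdot)|$, attained at linearly independent elements $\omega_1,\dots,\omega_R$. Minkowski's second theorem gives $\prod_i\lambda_i\le|D_L|^{1/2}$.

Fix $i$, and let $V$ and $W$ be spanned by the first $i$ and the first $R+1-i$ of these elements. The products $vw$, with $v\in V$ and $w\in W$, span $L$. Otherwise there would be $c\in L^\times$ such that $cV$ is orthogonal to $W$ under the trace form, which is impossible because $\dim V+\dim W>R$. Hence $\lambda_R\le\lambda_i\lambda_{R+1-i}$. Taking the product over all $i$ gives $\lambda_R^R\le|D_L|$.
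\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} W.~D.~Banks. Landau-Siegel zeros over a base field and effective Brauer-Siegel. arXiv:2610.31402, 2026.

\bibitem{BSTTTZ} M.~Bhargava, A.~Shankar, T.~Taniguchi, F.~Thorne, J.~Tsimerman and Y.~Zhao. Bounds on 2-torsion in class groups of number fields and integral points on elliptic curves. \emph{J. Amer. Math. Soc.} 33 (2020), 1087--1099.

\bibitem{BS} J.-F.~Biasse and F.~Song. An efficient quantum algorithm for computing $S$-units and its applications. arXiv:2510.02280, 2025. Detailed version of a paper in \emph{Proc. SODA 2016}.

\bibitem{BdS} J.~Borger and B.~de Smit. Explicit class field theory and the algebraic geometry of $\Lambda$-rings. arXiv:1809.02295, 2018.

\bibitem{BC} J.-B.~Bost and A.~Connes. Hecke algebras, type III factors and phase transitions with spontaneous symmetry breaking in number theory. \emph{Selecta Math.} 1 (1995), 411--457.

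\bibitem{CS} H.~Cohen and P.~Stevenhagen. Computational class field theory. In \emph{Algorithmic Number Theory}, MSRI Publ. 44, 2008, 497--534.

\bibitem{CMR} A.~Connes, M.~Marcolli and N.~Ramachandran. KMS states and complex multiplication. \emph{Selecta Math.} 11 (2005), 325--347.

\bibitem{DK} S.~Dasgupta and M.~Kakde. Brumer-Stark units and explicit class field theory. arXiv:2103.02516, 2021.

\bibitem{EH} K.~Eisentr\"ager and S.~Hallgren. Algorithms for ray class groups and Hilbert class fields. \emph{Proc. SODA 2010}.

\bibitem{EHKS} K.~Eisentr\"ager, S.~Hallgren, A.~Kitaev and F.~Song. A quantum algorithm for computing the unit group of an arbitrary degree number field. \emph{Proc. STOC 2014}.

\bibitem{Fi} C.~Fieker. Computing class fields via the Artin map. \emph{Math. Comp.} 70 (2001), 1293--1303.

\bibitem{Ki} A.~Yu.~Kitaev. Quantum measurements and the Abelian stabilizer problem. arXiv:quant-ph/9511026, 1995.

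\bibitem{Le} H.~W.~Lenstra, Jr. Algorithms in algebraic number theory. \emph{Bull. Amer. Math. Soc.} 26 (1992), 211--244.

\bibitem{Op} OpenAI. Uniform exclusion of Landau--Siegel zeros. Preprint, October 2026, \url{github.com/openai/math}.

\bibitem{Ph} P.~Philippon. Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs. \emph{Bull. Soc. Math. France} 114 (1986), 355--383.

\bibitem{Ro} P.~Roquette. On class field towers. In J.~W.~S.~Cassels and A.~Fr\"ohlich (eds.), \emph{Algebraic Number Theory}, Academic Press, 1967.

\bibitem{Sh} P.~W.~Shor. Polynomial-time algorithms for prime factorization and discrete logarithms on a quantum computer. \emph{SIAM J. Comput.} 26 (1997), 1484--1509.

\bibitem{Th} J.~Thorner. A quasi-Riemann hypothesis for Dedekind zeta functions. Hexagon preprint 2610.00200, 2026.

\bibitem{Y1} B.~Yalkinoglu. On arithmetic models and functoriality of Bost-Connes systems. With an appendix by Sergey Neshveyev. \emph{Invent. Math.} 191 (2013), 383--425.

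\bibitem{Y2} B.~Yalkinoglu. Fermat curves and explicit class field theory for real quadratic number fields. arXiv:2611.01201, 2026.

\end{thebibliography}

\end{document}
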